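# Finite-time blow-up for the polyatomic Boltzmann equation with hard spheres and hard potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alonso and Li proved that the Boltzmann system for mixtures of monatomic and polyatomic gases is globally well posed near equilibrium. We show that for large data it is not. Take hard-sphere kernels and any mixture of a monatomic gas with a gas having at least three internal degrees of freedom. Then every equilibrium at rest has a positive, smooth, compactly supported perturbation whose solution reaches infinite density and temperature in finite time. With more internal degrees of freedom, the same holds for all cutoff hard potentials and for Maxwell kernels. Blow-up from localized data was previously known only for kernels growing faster than $|v-v_*|^{\sqrt3}$.

## 1. Introduction

### 1.1 The model

Species $i=1,\dots,n$ has mass $m_i>0$ and $\delta_i\in\{0\}\cup[2,\infty)$ internal degrees of freedom. Put $D_i=3+\delta_i$ and $\bar D=\max_i D_i$.

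- A monatomic particle ($\delta_i=0$) has state $Z=v\in\mathcal Z_i=\mathbb R^3$, with $dZ=dv$ and $I=0$.
- A polyatomic particle has state $Z=(v,I)\in\mathcal Z_i=\mathbb R^3\times[0,\infty)$, with $dZ=dv\,I^{\delta_i/2-1}dI$.

Let $\mathcal Z$ be the disjoint union of the $\mathcal Z_i$, and let $e=m_i|v|^2/2+I$ be the energy.

Two particles $Z\in\mathcal Z_i$, $Z_*\in\mathcal Z_j$ have centre-of-mass velocity $V$, reduced mass $\mu_{ij}$, and collision energy $E=\mu_{ij}|v-v_*|^2/2+I+I_*$. Draw $\mathbf n$ uniformly from $\mathbb S^2$, and $(R_0,R_1,R_2)$ from the Dirichlet law with parameters $(3/2,\delta_i/2,\delta_j/2)$. A zero parameter means a zero fraction. The outgoing states $Z',Z'_*$ have the same species and the same $V$, and
$$v'-v'_*=\sqrt{2R_0E/\mu_{ij}}\;\mathbf n,\qquad I'=R_1E,\qquad I'_*=R_2E .$$
This is the Borgnakke–Larsen law $\pi$. It is the conditional law of $dZ\,dZ_*$ given the species, $V$ and $E$. Hence $d\pi\,dZ\,dZ_*$ is symmetric in the incoming and outgoing pairs.

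With $\mathcal T=\partial_t+v\cdot\nabla_x$ and $x\in\mathbb R^3$, the Boltzmann equation is
$$\mathcal TF=Q(F,F),\qquad Q(f,g)=\iint B\,(f'g'_*-fg_*)\,d\pi\,dZ_*=:Q^+(f,g)-f\Lambda(g).\tag{1.1}$$
The kernel $B$ is measurable. It is invariant under exchange of the two particles, exchange of the incoming and outgoing pairs, and orthogonal transformations of the velocities. It satisfies
$$B\asymp E^{\gamma/2},\qquad 0\le\gamma\le2 .\tag{1.2}$$
For $0<\gamma\le1$ this contains the model of Alonso and Li [1], whose unknown for a polyatomic species is $I^{\delta_i/2-1}F$. The hard-sphere case is $\gamma=1$ and the Maxwell case is $\gamma=0$.

The collision invariants are spanned by $\mathbf 1_{\mathcal Z_i}$, the momentum and $e$ [3]. A function is *microscopic* if its integrals against them vanish. A *Maxwellian* is a positive multiple of $\exp(-(m_i|v-u|^2/2+I)/\theta)$ on each $\mathcal Z_i$. The number densities $\rho_i$, velocity $u$ and temperature $\theta$ of $F$ are those of the Maxwellian with the same moments. We write $L^2_k=L^2((1+e)^kdZ)$.

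### 1.2 Previous results

Equation (1.1) has global solutions near equilibrium [1] and global renormalized solutions for large data [12].

For a single monatomic gas, blow-up has been obtained by lifting smooth Euler implosions, of the kind discovered by Merle, Raphaël, Rodnianski and Szeftel [13, 14]. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [2] did this for the Landau equation. Jiang, Shao, Wei, Zhang and Zhou [10] did it for the cutoff Boltzmann equation.

Both results need $\gamma>\sqrt3$, whereas hard spheres and inverse power laws have $\gamma\le1$. Golding, Henderson and Silvestre [8] showed that the known smooth monatomic implosions cannot be lifted in this way when $\gamma<\sqrt3$. Singular homoenergetic solutions exist in that range (see [6]), but they are not localized and have infinite energy.

### 1.3 The result

**Theorem 1.** *There is a set $\mathscr E\subset(3,\infty)$, possibly empty and without accumulation points in $(3,\infty)$, with the following property. Assume (1.2) and*
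$$\bar D>\max\Big\{3,\ \big(1+\sqrt{4-2\gamma}\,\big)^2\Big\}.\tag{1.3}$$
*If all the $D_i$ are equal, assume also that $\bar D\notin\mathscr E$. Let $M_\infty$ be any Maxwellian with $u=0$, and let $\varepsilon>0$.*

*Then for all large $s$ and $k$ there are $T>0$ and a datum $F_0>0$, with $F_0-M_\infty\in C_c^\infty(\mathbb R^3\times\mathcal Z)$ supported in $|x|\le\varepsilon$, such that:*

1. *Equation (1.1) has a unique solution $F\in M_\infty+C([0,T);H^s_xL^2_k)$ with datum $F_0$, and $F\ge0$.*
2. *Outside any neighbourhood of $x=0$, the $H^s_xL^2_k$ norm of $F-M_\infty$ stays bounded as $t\uparrow T$.*
3. *There are $D>3$, $r>1$ and positive constants $C_i,C'$ such that, as $t\uparrow T$,*
$$\rho_i(t,0)\sim C_i(T-t)^{-D(1-1/r)},\qquad \theta(t,0)\sim C'(T-t)^{-2(1-1/r)} .$$

For hard spheres, (1.3) reads $\max_i\delta_i>2\sqrt2$. This includes $\delta_i=3$, the value for rigid nonlinear molecules. For Maxwell kernels it reads $\max_i\delta_i>6$. The masses are arbitrary, and $\mathscr E$ plays no role for a mixture of monatomic and polyatomic gases.

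To my knowledge this is the first blow-up from localized smooth data for a Boltzmann equation with $\gamma\le1$. Uniqueness also holds against the mild solutions of [1] (Lemma 5), so the smallness hypothesis of [1] cannot be removed. Purely monatomic or diatomic hard spheres are not covered.

### 1.4 The Euler input

Write $\tau=T-t$. A *$(D,r)$-profile*, with $r>1$, is a pair of functions $U$ and $\Sigma>0$ on $[0,\infty)$ with three properties.

**(P1)** The pair
$$(u_\circ,S_\circ)=r^{-1}\tau^{1/r-1}\Big(U(y)\frac{x}{|x|},\ \Sigma(y)\Big),\qquad y=\frac{|x|}{\tau^{1/r}},$$
is smooth for $t<T$. It solves $\dot u+S\nabla S/D=0$ and $\dot S+S\operatorname{div}u/D=0$, where the dot is $\partial_t+u\cdot\nabla$.

**(P2)** $|U^{(j)}|+|\Sigma^{(j)}|\le C_j(1+y)^{1-r-j}$ for all $j\ge0$, and $\Sigma\gtrsim(1+y)^{1-r}$.

**(P3)** $\inf_y\,(1+U'-|\Sigma'|/D)>0$.

**Theorem A** ([13, Theorem 1.2, Lemmas 1.4–1.6]). *There is a set $\mathscr E$ as above such that, for each $D\in(3,\infty)\setminus\mathscr E$, there are $(D,r)$-profiles for a sequence of speeds $r\uparrow1+2/(1+\sqrt D)^2$.*

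In the notation of [13], $d=3$, $\ell=D$, $U=-yw$ and $\Sigma=Dy\sigma$. Property (P3) is their repulsivity inside and outside the light cone. Property (P2) holds because the trajectory ends at the node $(w,\sigma)=(0,0)$. Near that node $yw'=-rw+O(w^2+\sigma^2)$ and $y\sigma'=-r\sigma(1+O(|w|+\sigma))$.

The set $\mathscr E$ is the zero set of a holomorphic function. The fact that this function is not identically zero is checked in [13] by numerical evaluation of an explicit convergent series. The next theorem does not depend on that check.

**Theorem 2.** *Assume (1.2). Let $\alpha_i>0$, $\sum\alpha_i=1$ and $D=\sum\alpha_iD_i$. Suppose that a $(D,r)$-profile exists with*
$$\kappa:=(r-1)(D+\gamma)-r>0 .$$
*Then the conclusions of Theorem 1 hold with these $D$ and $r$. Moreover, for some $\sigma>0$ and all $|x|\le\min(\varepsilon,1)/2$,*
$$\Big|\frac{\rho_i}{\alpha_iS_\circ^D}-1\Big|+\Big|\frac{\theta}{p_0S_\circ^2}-1\Big|+\frac{|u-u_\circ|}{S_\circ}\lesssim(|x|+\tau^{1/r})^\sigma,\qquad p_0=\frac{\sum\alpha_im_i}{D(D+2)} .\tag{1.4}$$

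*Proof of Theorem 1.* At $r=1+2/(1+\sqrt D)^2$, the inequality $\kappa>0$ is equivalent to $(\sqrt D-1)^2>4-2\gamma$. If the $D_i$ are not all equal, then $\sum\alpha_iD_i$ takes every value in $(\min D_i,\bar D)$, and we choose $D\notin\mathscr E$ close to $\bar D$. Otherwise $D=\bar D$. Now apply Theorems A and 2. ∎

### 1.5 Method and credit

At length scale $\ell$, the Knudsen number of the implosion is $\ell^\kappa$. Internal energy makes the density grow like $\theta^{D/2}$ rather than $\theta^{3/2}$, which is what permits $\kappa>0$ for $\gamma\le1$.

The lifting strategy is due to [2, 10]. Damping of high derivatives by (P3), and the removal of unstable modes by a topological argument, come from [14, 4]. The decomposition around the true local Maxwellian is from [11]. Gaussian weights with polynomial tails, the pressure variable and the combined unknown (6.1) appear in [10]. See [5, 9] for earlier treatments of velocity tails.

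Three ingredients are new.

- Lemma 1 is a tail estimate for arbitrary masses and internal energies.
- The weight is a *sum* of a Maxwellian and a tail, so the linearized quadratic form splits exactly.
- The tail exponent depends on the number of derivatives, so that free transport loses no power of $v$. In [10] this loss is absorbed using $\gamma>1$.

## 2. Collision estimates

In this section
$$\nu=(1+e)^{\gamma/2},\qquad P_k=(1+e)^{-k-D_i/2}\ \text{ on }\mathcal Z_i,\qquad H=e+e_* .$$
Constants depend on $B$ only through (1.2). They do not depend on $k$ unless indexed by it.

**Lemma 1.** *Order the outgoing particles by energy as $Z^{\rm slow},Z^{\rm fast}$. There are numbers $\epsilon_k\to0$ such that, for $k\ge\bar D$,*
$$\iint B\,P_2(Z^{\rm slow})P_k(Z^{\rm fast})\,d\pi\,dZ_*\le\Big(\epsilon_k+\frac{C_k}{1+e}\Big)\nu P_k(Z).$$

*Proof.* Let $Z\in\mathcal Z_i$ and fix the species $j$ of $Z_*$. For $e\le1$ the claim is clear, since the integrand is at most $C_k(1+e_*)^{-k}$. Let $e\ge1$. Let $Z^\flat$ be one of $Z',Z'_*$. Call its species $a$, and that of the other outgoing particle $b$.

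**Step 1.** We claim that for $A\ge1$ and $z>0$,
$$\int_{e_*\le ze}\pi(e^\flat\le A)\,dZ_*\le CA^{D_a/2}\,e^{(D_j-D_a)/2}\,z^{1/2}(1+z)^{\bar D/2}.\tag{2.1}$$
If $A\gtrsim e$, this follows from $\pi\le1$, so let $A\ll e$. If the event $e^\flat\le A$ can occur, the other particle has energy at least $H-A$, and hence $E\asymp H$. We have
$$v^\flat=V\pm\varrho\sqrt{R_0}\,\mathbf n,\qquad I^\flat=R^\flat E,\qquad \varrho=\frac{m_b}{m_i+m_j}\sqrt{2E/\mu_{ij}}\asymp\sqrt H .$$

Suppose $\delta_b\ge2$. Then $Z^\flat$ has density $CE^{-D_a/2}(1-R_0-R^\flat)^{\delta_b/2-1}\le CE^{-D_a/2}$ with respect to $dZ$. So $\pi(e^\flat\le A)\le C(A/H)^{D_a/2}$, which gives (2.1).

Suppose $\delta_b=0$, so that $R_0=1-R^\flat$. The event $I^\flat\le A$ has probability at most $C(A/H)^{\delta_a/2}$. On this event, $e^\flat\le A$ implies $|V\pm\varrho\mathbf n|\le C\sqrt A$. That condition has probability at most $CA/H$, and it forces $\big||V|-\varrho\big|\le C\sqrt A$. Thus
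$$\pi(e^\flat\le A)\le C(A/H)^{1+\delta_a/2}\,\mathbf 1_{|\Phi|\le\Delta},\qquad \Delta=C\sqrt{A(1+z)e},$$
where
$$\Phi=(m_i+m_j)^2(|V|^2-\varrho^2)=|m_iv+m_jv_*|^2-m_b^2|v-v_*|^2-2m_b^2(I+I_*)/\mu_{ij}.$$
For fixed $I_*$, the set $\{v_*:|v_*|^2\le Cze,\ |\Phi|\le\Delta\}$ has volume at most $C\Delta\sqrt{ze}\,(1+z)$. There are three cases.

- If $m_b\ne m_j$, the set lies in a spherical shell whose plane sections have area at most $C\Delta$.
- If $m_b=m_j$ and $|v|^2\gtrsim e/(1+z)$, it lies in a slab of width $C\Delta/|v|$.
- If $m_b=m_j$ and $|v|^2\ll e/(1+z)$, then $I\ge e/2$ and $-\Phi\gtrsim e$. The set is empty unless $\Delta\gtrsim e$, and then the volume of the whole ball satisfies the bound.

Integration in $I_*$ adds a factor $C(ze)^{\delta_j/2}$, and (2.1) follows. The bounds on $\pi$ used only $A\ll H$, so we also record that for all $A\ge1$,
$$\pi(e^\flat\le A)\le CA/H.\tag{2.2}$$

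**Step 2.** Summing (2.1) over dyadic $A$ gives
$$\int_{e_*\le ze}\int P_1(Z^\flat)\,d\pi\,dZ_*\le Ce^{(D_j-D_a)/2}z^{1/2}(1+z)^{\bar D/2}.$$
Let $Z^\flat$ be the slow particle. If $e^\flat\le(1+H)/k$, then $P_k(Z^{\rm fast})\le C(1+H)^{-k-D_b/2}$. Otherwise the same bound holds with $C_k$, and $P_2(Z^\flat)\le kP_1(Z^\flat)/(1+e)$. For $ze/2<e_*\le ze$, the integrand is therefore at most
$$\Big(C+\frac{C_k}{1+e}\Big)\nu\,(1+e)^{-k-D_b/2}(1+z/4)^{-k}P_1(Z^\flat).$$
Sum over $z\in2^{\mathbb Z}$ and use $D_a+D_b=D_i+D_j$. This proves the lemma with $\epsilon_k=C\sum_zz^{1/2}(1+z)^{\bar D/2}(1+z/4)^{-k}$, which tends to zero by dominated convergence. ∎

Let $M$ range over a compact set $\mathcal K$ of Maxwellians. Put
$$L_Mf=Q(M,f)+Q(f,M)=K_Mf-\Lambda(M)f .$$
By (1.2), $c_1\nu\le\Lambda(M)\le C\nu$ for some $c_1>0$. Let $\Pi$ be the orthogonal projection of $L^2(M)$ onto the collision invariants. Let $\mathbb Pf$ be the product of $M$ with a collision invariant that has the same moments as $f$.

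**Lemma 2.** *$\mathscr D(\phi):=-\int L_M(M\phi)\,\phi\,dZ\gtrsim\int\nu M(\phi-\Pi\phi)^2dZ$.*

Results of this type are in [3, 1]. We give a proof for the whole range (1.2).

*Proof.* We have $4\mathscr D=\int BMM_*(\phi+\phi_*-\phi'-\phi'_*)^2$. The right side of the claim is comparable to the squared $L^2(\nu M)$-distance from $\phi$ to the invariants. By comparison, translation and dilation, we may take $B=E^{\gamma/2}$ and one fixed $M$. The null space of $\mathscr D$ consists of the invariants. So it suffices to write $\mathscr D$ as a coercive form plus a compact form on $L^2(\nu M)$.

With norms in $L^2(BMM_*\,dZ\,dZ_*)$,
$$2\mathscr D=\|\phi+\phi_*\|^2-\Big\|\int(\phi'+\phi'_*)\,d\pi\Big\|^2 .$$
The first term is $2\int\Lambda(M)M\phi^2$ plus a Hilbert–Schmidt form. It remains to show that $\mathcal S\phi=\int\phi'\,d\pi$ is compact.

Split this integral according to whether $e'_*>A$. Cauchy–Schwarz and (2.2) give
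$$\|\mathbf 1_{H>R}\,\mathcal S\|^2\le C\int_{e>A}\nu M\,dZ+CA/R .$$
So it suffices to treat $\mathcal S:L^2(e\le R)\to L^2(E\le R)$ without weights. By Jensen's inequality, the part $E<\epsilon$ has squared norm $O(\epsilon^{3/2})$.

For $\epsilon\le E\le R$, the Fourier transform of $\mathcal S\phi$ in $V$ is
$$\mathbb E\big[\hat\phi(\xi,R_1E)\operatorname{sinc}(\varrho\sqrt{R_0}\,|\xi|)\big].$$
By Cauchy–Schwarz, large $\xi$ contribute an operator of small norm. For bounded $\xi$ these expressions are uniformly bounded linear functionals of $\phi$, so they define a Hilbert–Schmidt operator. ∎

Write $|f|_W^2=\int f^2/W$ and $|f|_{W,\nu}^2=\int\nu f^2/W$.

**Lemma 3.** *There is $k_*\ge\bar D+5$ with the following property. Let $k_*\le k'\le k$ and $0<\eta\le1$, and put $W=M+\eta P_k$, $W'=M+\eta P_{k'}$. Then*
$$\Big|\int Q^+(f,g)\phi\Big|+\Big|\int f\Lambda(g)\phi\Big|\le C_k\big(|f|_{W'}|g|_{W,\nu}+|g|_{W'}|f|_{W,\nu}\big)\Big(\int\nu W\phi^2\Big)^{1/2},\tag{2.3}$$
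$$\Big|\int(K_Mg)\phi\Big|\le|g|_{W,\nu}\Big[\frac{c_1}8\Big(\int\nu W\phi^2\Big)^{1/2}+C_{k,\eta}\Big(\int M\phi^2\Big)^{1/2}\Big],\tag{2.4}$$
$$\int (L_Mf)\,f/W\le-c_2|f-\mathbb Pf|^2_{W,\nu}+C_k\,\eta\,|f|_W^2,\qquad c_2>0 .\tag{2.5}$$
*Inequality (2.4) also holds with $P_k$ in place of $W$ and $C_k$ in place of $C_{k,\eta}$.*

*Proof of (2.3).* We have
$$W'(Z^{\rm slow})W(Z^{\rm fast})\le MM_*+C_k\eta P_2(Z^{\rm slow})P_k(Z^{\rm fast}).$$
By Lemma 1, the integral of this against $B\,d\pi\,dZ_*$ is at most $C_k\nu W$. Apply Cauchy–Schwarz with weight $W'$ on the slow particle and $W$ on the fast one. Since $B\le C\nu(Z^{\rm fast})$, this bounds the gain term. For the loss term use $|\Lambda(g)|\le C\nu|g|_{W'}$.

*Proof of (2.4).* Bound a slow $M$ by $CP_2$ and a fast $M$ by $C_kP_{k+1}$. Lemma 1 gives
$$Q^+(P_k,M)+Q^+(M,P_k)\le\Big(C\epsilon_k+\frac{C_k}{1+e}\Big)\nu P_k\le2C\epsilon_k\nu P_k+C'_kM .$$
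The same holds for $W$ with a constant $C_{k,\eta}$, because $Q^+(M,M)\le C_k\eta^{-1}\nu W/(1+e)$. By Cauchy–Schwarz,
$$\Big|\int Q^+(g,M)\phi\Big|^2\le\int\Lambda(M)\frac{g^2}W\int Q^+(W,M)\phi^2,$$
and likewise for $Q^+(M,g)$. Finally, $|\int M\Lambda(g)\phi|\le C|g|_W(\int M\phi^2)^{1/2}$. Take $k_*$ large. The proof for $P_k$ is identical.

*Proof of (2.5).* Put $\phi=f/W$. Then
$$\int(L_Mf)\phi=\int L_M(M\phi)\phi+\eta\int L_M(P_k\phi)\phi .$$
By Lemma 2 and (2.4) for $P_k$, this is at most
$$-C^{-1}\Big[\int\nu M(\phi-\Pi\phi)^2+\eta\int\nu P_k\phi^2\Big]+C_k\eta\int M\phi^2 .$$
The bracket controls $|f-\mathbb Pf|^2_{W,\nu}$, since $f-\mathbb Pf=M(\phi-\Pi\phi)+\eta P_k\phi-\eta\mathbb P(P_k\phi)$. ∎

## 3. Background, scales and weights

Fix the data of Theorem 2 with $\varepsilon\le1$, and put $\sigma=\min(\kappa/14,1/2)$. We choose, in this order, $s\ge6$ large, $N$ large, $\delta$ small and $T$ small. Constants $C$ may depend on $s$ and $N$, but not on $\delta$ or $T$. **The constants $c_0$ and $C_0$ depend on none of the four.**

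### 3.1 Fluid variables

Parametrize Maxwellians $M[q]$ by $q=(u,S,\zeta_1,\dots,\zeta_n)$, where
$$\rho_i=\zeta_iS^D,\qquad \theta=p_0S^2\big/\textstyle\sum\zeta_i .$$
The Euler system says that $\mathcal TM[q]$ is microscopic. In these variables it reads
$$\dot u+\frac{\sum\alpha_im_i}{D\sum\zeta_im_i}S\nabla S=0,\qquad\dot S+gS\operatorname{div}u=0,\qquad\dot\zeta_i+(1-Dg)\zeta_i\operatorname{div}u=0,\tag{3.1}$$
with $g=(1+2\sum\zeta_i/\sum\zeta_iD_i)/(D+2)$. At $\zeta=\alpha$ we have $g=1/D$, so $q_\circ=(u_\circ,S_\circ,\alpha)$ is a solution.

Let $M_\infty=M[q_\infty]$. Let $\chi$ be a radial cutoff, equal to $1$ on $\Omega=\{|x|\le\varepsilon/2\}$ and supported in $|x|\le\varepsilon$. Put
$$\bar q=(\bar u,\bar S,\bar\zeta)=\chi q_\circ+(1-\chi)q_\infty,\qquad\bar M=M[\bar q].$$
The local length, speed, transport rate and collision rate are
$$\ell=\min\{1,(|x|^r+K_0\tau)^{1/r}\},\qquad c=\ell^{1-r},\qquad\omega=c/\ell,\qquad\lambda=c^{D+\gamma}=\omega\ell^{-\kappa}.$$
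The constant $K_0$ depends only on the profile and is fixed in Lemma 6. We have $|\nabla\ell|\le1$ and $|\partial_t\ell|\le C_0\omega\ell$. Also $\ell<1$ on $\Omega$, and $\ell\asymp1$ for $|x|\ge\varepsilon/4$.

By (P1) and (P2), $\bar S\asymp c$ and $|\bar u|\lesssim c$. Each space derivative of $\bar q$ costs a factor $\ell^{-1}$, and a time derivative costs $\omega$.

Write $q=\bar q+\mathsf Sa$, where $\mathsf S$ multiplies the $(u,S)$ components by $\bar S$ and leaves the others unchanged. Put $\mathcal M=M[q]$. The left side of (3.1), multiplied by $\mathsf S^{-1}$, is
$$\mathsf E(a)=\partial_ta+A(t,x,a)\cdot\nabla a+\mathsf b(t,x,a).\tag{3.2}$$
For small $a$ we have $A=O(c)$ and $\mathsf b=O(\omega)$. These bounds persist under $\ell^m\nabla_x^m\nabla_a^{m'}$. The function $\mathsf b$ vanishes for $|x|\ge\varepsilon$. On $\Omega$ we have $\mathsf b(t,x,0)=0$, and $\bar A=A(t,x,0)$ is given by
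$$\bar A\cdot\xi=u_\circ\cdot\xi+D^{-1}S_\circ J(\xi),\qquad J(\xi)(u,S,\zeta)=(S\xi,\ \xi\cdot u,\ 0).$$
Let $|a|_j^2=\sum_{m\le j}|\ell^m\nabla^ma|^2$, with $|a|_{-1}=0$.

We call $F$ *equivariant* if $F(t,Ox,Ov,I)=F(t,x,v,I)$ for all $O\in O(3)$. For $a$, this means that the $u$ component is a radial vector field and the other components are radial functions.

### 3.2 Weights

At each $(t,x)$ use the local units $\hat Z=(v/c,I/c^2)$ and $\hat f=c^{D_i-D}f$. Then
$$\langle f\rangle:=c^{-D}\int f\,dZ=\int\hat f\,d\hat Z .$$
In these units $M[u,S,\zeta]$ becomes $M[u/c,S/c,\zeta]$. So for small $a$, the Maxwellian $\mathcal M$ stays in a fixed compact set $\mathcal K$. The operator $Q$ becomes $\lambda\hat Q$, where $\hat Q$ satisfies (1.2) with the same constants.

Section 2 therefore applies, with $\langle\cdot\rangle$ as the integral and a factor $\lambda$ in collision terms. From now on
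$$\hat e=e/c^2,\qquad\nu=(1+\hat e)^{\gamma/2},\qquad P_k=c^{D-D_i}(1+\hat e)^{-k-D_i/2},\qquad|f|_W^2=\langle f^2/W\rangle .$$
All derivatives are taken at fixed $Z$.

For $0\le j\le s$ define
$$\mathsf w=\ell^{-3-5\sigma},\qquad\eta=\ell^N,\qquad k_j=\frac{N+3+5\sigma-2j}{2(r-1)}-D,\qquad W_j=\bar M+\eta P_{k_j}.$$
Thus $W_0\le\dots\le W_s$. Take $N$ so large that $\lambda\eta\le1$ and $k_s\ge k\ge k_*+\bar D$, where $k$ is the exponent in the theorem. The $k_j$ are chosen so that
$$\mathcal W_j:=c^D\mathsf w^{-1}\ell^{-2j}W_j=c^D\mathsf w^{-1}\ell^{-2j}\bar M+(c^2+e)^{-k_j-D_i/2}.\tag{3.3}$$
Free transport acts boundedly on the last term, because uniformly in $Z$,
$$|\mathcal T\log(c^2+e)|\le C_0\frac{c^2(\omega+|v|/\ell)}{c^2+e}\le C_0\omega .\tag{3.4}$$

Our norms are
$$[f]_j^2=\sum_{m\le j}|\ell^m\nabla^mf|^2_{W_m},\qquad\|f\|^2=\int\mathsf w[f]_s^2\,dx,\qquad\|f\|_*^2=\sum_{j\le s}\int\mathsf w\lambda|\ell^j\nabla^jf|^2_{W_j,\nu}\,dx .$$

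**Lemma 4.**

(i) *For $M\in\mathcal K$ in local units, $(1+\hat e)^3M\le C\ell^{-\kappa/2}(M+\eta P_{k_j})$. Changing the parameters of $M$ by $O(\ell^\sigma)$ changes $M+\eta P_{k_j}$ by a bounded factor.*

(ii) *For $m\le s-2$ and every $x$,*
$$|\ell^m\nabla^mf|_{W_{m+2}}\le C\ell^\sigma\|f\|,\qquad\lambda^{1/2}|\ell^m\nabla^mf|_{W_{m+2},\nu}\le C\|f\|_* .$$

(iii) *For $m+m'\le j\le s$,*
$$\int\mathsf w\lambda\,|\ell^m\nabla^mf|^2_{W_s}\,|\ell^{m'}\nabla^{m'}g|^2_{W_j,\nu}\,dx\le C\|f\|^2\|g\|_*^2 .$$

(iv) *Let $f=F-\bar M$ satisfy $\|f\|\le2\delta$. Then $F=\mathcal M+G$ for a unique small $a$ and a microscopic $G$. Moreover $|a|_{s-2}\le C\delta\ell^\sigma$, and for $j\le s$,*
$$|\ell^j\nabla^j(\mathcal M-\bar M)|_{W_0,\nu}\le C|a|_j\le C\sum_{m\le j}|\ell^m\nabla^mf|_{W_s}.$$
*In particular, $\|f\|^2\asymp\|G\|^2+\int\mathsf w|a|_s^2\,dx$.*

*Proof.* (i) Where $1+\hat e\le\ell^{-\sigma}$, both claims are immediate. Elsewhere, Gaussian decay gives $(1+\hat e)^3M\le C\ell^NP_{k_0}$.

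(ii) Consider the ball of radius $\ell^{1+\sigma}/2$ around $x$. By (i), all weights on it are comparable to their values at $x$. Apply the embedding $H^2\subset L^\infty$ for Hilbert-valued functions on this ball, and use $\ell^{-3(1+\sigma)}=\ell^{2\sigma}\mathsf w$.

(iii) If $m\le1$, apply the first bound of (ii) to $f$. Otherwise $m'+2\le j$, and we apply the second bound to $g$.

(iv) The moments of $f$ in local units are bounded by $C|f|_{W_s}$. By the inverse function theorem, $a$ is a smooth function of these moments and of the background, and it vanishes when the moments do. Now use the chain rule. In a product of derivatives of total order at most $s+1$, all factors but one have order at most $s-2$, and (ii) bounds those factors. We will use this last observation again without comment. ∎

Put $\psi=\nabla_a\log\mathcal M$ and $\mathsf H=\langle\mathcal M\,\psi\otimes\psi\rangle$. The components of $\psi$ form a basis of the collision invariants, and $c_0\le\mathsf H\le C_0$. From now on $\mathbb P$ refers to $\mathcal M$. By the definition of the Euler system,
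$$\mathbb P(\mathcal T\mathcal M)=\mathcal M\psi\cdot\mathsf E(a),\qquad\langle(v\cdot\xi)\,\mathcal M\,\psi\otimes\psi\rangle=\mathsf H\,(A\cdot\xi).\tag{3.5}$$
On $\Omega$ and at $a=0$, the second identity shows that $\mathsf HJ(\xi)$ is symmetric. Hence $\mathsf H$ commutes with every $J(\xi)$ there.

If $F=\mathcal M+G$ solves (1.1), taking moments gives
$$\mathsf E(a)=\mathsf g:=-\mathsf H^{-1}\langle\psi\,v\cdot\nabla G\rangle .$$
For $1\le j\le s$, Lemma 4 gives
$$|\mathsf g|\le C\delta\omega,\qquad|\mathsf g|_{j-1}\le C\omega\big([G]_j+\delta\ell^\sigma|a|_{j-1}\big).\tag{3.6}$$

## 4. Local theory

**Lemma 5.** *For each $t_*<T$ there is $\Delta t>0$ with the following property. Suppose $t_1\le t_*$, $F(t_1)\ge0$ and $\|F(t_1)-\bar M(t_1)\|\le2\delta$. Then (1.1) has a solution $F\ge0$ on $[t_1,t_1+\Delta t]$ such that $F-\bar M$ is continuous in $\|\cdot\|$ and square integrable in $\|\cdot\|_*$. It depends continuously on the datum in these norms, and it is equivariant if the datum is.*

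*While $\|F-\bar M\|\le2\delta$, it is the only solution in $M_\infty+C_tH^2_xL^2_k$. It also agrees with any mild solution that has the same datum and is locally bounded in the Gaussian-weighted class of [1].*

*Proof.* Starting from $F^0=\bar M$, iterate
$$\mathcal TF^{m+1}+\Lambda(F^m)F^{m+1}=Q^+(F^m,F^m).$$
This preserves nonnegativity and equivariance. For $f=F^{m+1}-\bar M$ and $g=F^m-\bar M$ it reads
$$\mathcal Tf+\Lambda(\bar M)f=K_{\bar M}g+Q^+(g,g)-f\Lambda(g)-\mathcal T\bar M .$$
Apply $\nabla^j$, multiply by $\nabla^jf/\mathcal W_j$, integrate, and sum with coefficients $\vartheta^j$. Let $C_*$ denote constants that depend on $T-t_*$. The terms are estimated as follows.

- By (3.3) and (3.4), $|\mathcal T\mathcal W_j|\le C_*\mathcal W_j$.
- The term $K_{\bar M}\nabla^jg$ is bounded by (2.4).
- Linear terms in which a derivative falls on $\bar M$ have lower order. By (2.3) they contribute $C\vartheta^{1/2}(\|f\|_*+\|g\|_*)\|f\|_*$.
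- Quadratic terms are bounded by (2.3) and Lemma 4(iii).

Fix $\vartheta$ small. In the norms with coefficients $\vartheta^j$ we obtain
$$\frac d{dt}\|f\|^2+c_1\|f\|_*^2\le\frac{c_1}8\|g\|_*^2+C_*(1+\|f\|^2)+C\big(\|f\|^2+\|g\|^2\big)\big(\|f\|_*^2+\|g\|_*^2\big).$$
Differences satisfy the corresponding estimate without the source term.

Use the norm $(\sup_t\|f\|^2+c_1\int\|f\|_*^2dt)^{1/2}$, and take $\Delta t$ small in terms of $C_*$. Work on a ball whose small radius depends only on $C$. Each step is then solvable, since $f\Lambda(g)$ is a small perturbation of an equation solved explicitly along straight lines. The iteration is a contraction on this ball. This gives existence and continuous dependence.

For uniqueness, let $\tilde F=\bar M+\tilde f$ be another solution, and write $F=\bar M+f$. The difference $d=\tilde F-F$ solves
$$\mathcal Td=L_{\bar M}d+Q(f,d)+Q(d,\tilde f).$$
Multiply by $(c^2+e)^{k_*+D_i/2}d$. Use (3.4), (2.4) for $P_{k_*}$, and (2.3) with $\eta=1$. Gronwall's lemma gives $d=0$ as long as $f$ and $\tilde f$ are small in $\sup_x|\cdot|_{P_{k_*}}$ and bounded in $\sup_x|\cdot|_{P_{k_*},\nu}$.

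For $f$ these conditions follow from Lemma 4(ii). For $\tilde f$ they hold just after the last time of coincidence, by right continuity in $L^\infty_xL^2_k$. A mild solution in the class of [1] has this continuity too. Indeed, after an elapsed time $t'$ it differs by $O(t')$ from the free transport of an $H^2_xL^2_k$ perturbation. ∎

## 5. The linearized Euler system

In this section only, we remove the cutoffs, so that $\bar q=q_\circ$ and $\ell=(|x|^r+K_0\tau)^{1/r}$ on all of $\mathbb R^3$. Nothing changes on $\Omega$. The linearization of (3.2), with a source $h$, is
$$\partial_ta+\bar A\cdot\nabla a+\mathsf Ca=h,\qquad\mathsf C=\nabla_a\mathsf b(t,x,0).\tag{5.1}$$

**Lemma 6.** *For large $K_0$ the following holds. Let $a$ be equivariant and put $b=\ell^j\nabla^ja$. Let $\mathsf H$ be a positive symmetric matrix commuting with all $J(\xi)$. Then*
$$\frac j\ell\,b\cdot\mathsf H(\partial_t\ell+\bar A\cdot\nabla\ell)b-b\cdot\mathsf H\,\ell^j[\nabla^j,\bar A]\cdot\nabla a\le-j\omega\,b\cdot\mathsf Hb+C_j|\mathsf H|\,\omega|a|_{j-1}|a|_j .$$

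*Proof.* Let $j\ge1$. Write $\varrho=|x|$, $u_\circ=u(\varrho)x/\varrho$ and $S_\circ=S(\varrho)$, and put $w=\nabla^{j-1}a$. Up to the stated error, the commutator contributes
$$-j\ell^{2j}\sum_\beta\partial_\beta w\cdot\mathsf H\,(\partial_\beta\bar A\cdot\nabla)w .$$
The tensor $w$ is equivariant, so its tangential derivatives are at most $C_j|w|/\varrho$. Smoothness at the origin and (P2) give $|u/\varrho-u'|+|S'|\le C\omega\varrho/\ell$.

Hence, within the same error, we may replace $\nabla u_\circ$ by $u'\,\mathrm{Id}$, and keep only radial derivatives in the term containing $\nabla S_\circ$. The operator $J(\xi)$ has norm $|\xi|$ for the $\mathsf H$ inner product. So, up to the error, the left side is at most $-j\,\Xi\,b\cdot\mathsf Hb$, where
$$\Xi=-\frac{\partial_t\ell}\ell-\Big(|u|+\frac SD\Big)\frac{|\nabla\ell|}\ell+u'-\frac{|S'|}D .$$
With $y=\varrho/\tau^{1/r}$, a direct computation gives
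$$r\ell^r\Xi=K_0\Big(1+U'-\frac{|\Sigma'|}D\Big)+y^r\Big(U'-\frac{|\Sigma'|}D\Big)-y^{r-1}\Big(|U|+\frac\Sigma D\Big).$$
The last two terms are bounded, by (P2). By (P3), $\Xi\ge\ell^{-r}=\omega$ for large $K_0$. ∎

For equivariant sources put
$$\|h\|_{\rm src}^2=\int_0^T\tau\int\mathsf w\ell^{-2\sigma}|h|^2_{s-1}\,dx\,dt .$$

**Proposition 7.** *Let $s$ be large. There are a finite-dimensional space $Y$ of equivariant $C_c^\infty$ functions and a linear map $h\mapsto\mathsf p(h)\in Y$ with $|\mathsf p(h)|\le C\|h\|_{\rm src}$, such that the solution of (5.1) with*
$$a(0,x)=T^{7\sigma/(2r)}p(x/T^{1/r})\tag{5.2}$$
*and $p=\mathsf p(h)$ satisfies*
$$\int_0^T\!\!\int\mathsf w\omega|a|^2_{s-1}\,dx\,dt\le CT^{2\sigma/r}\|h\|_{\rm src}^2 .$$
*Neither $Y$ nor $C$ depends on $T$.*

*Proof.* First take $h=0$ and equivariant $C_c^\infty$ data. The system is symmetric hyperbolic, so the solution is smooth and compactly supported. Lemma 6 with $\mathsf H=\mathrm{Id}$ gives
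$$\frac d{dt}\int\mathsf w\ell^{-2\sigma}|\ell^j\nabla^ja|^2\le\int\mathsf w\ell^{-2\sigma}\omega\Big[(C_0-2j)|\ell^j\nabla^ja|^2+C|a|^2_{j-1}\Big].$$
If $2(s-1)\ge C_0$, summing over $j\le s-1$ yields
$$\frac d{dt}\int\mathsf w\ell^{-2\sigma}|a|^2_{s-1}\le C\int\mathsf w\ell^{-2\sigma}\omega|a|^2_{s-2}.\tag{5.3}$$

Put $z=\log(T/\tau)$ and $\tilde a(z,y)=\tau^{-7\sigma/(2r)}a(t,\tau^{1/r}y)$. In these variables the equation is autonomous. The integral on the left of (5.3) becomes the square of a fixed Hilbert norm $\|\tilde a\|_X$. Let $X$ be the completion of the equivariant $C_c^\infty$ functions in this norm.

Inequality (5.3) becomes $\frac d{dz}\|\tilde a\|_X^2\le\mathsf k(\tilde a)$. The quadratic form $\mathsf k$ has one derivative fewer than the norm, and an extra weight $(|y|^r+K_0)^{-1}$. By Rellich's theorem it is compact on $X$.

We obtain a $C_0$-semigroup $\mathcal U(z)$ on $X$. For unit vectors $a_m\rightharpoonup0$, dominated convergence gives $\limsup\|\mathcal U(z)a_m\|_X\le1$. So the essential growth bound is at most $0$.

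By [7, Corollary IV.2.11 and Theorem V.3.1], the spectrum of the generator in any half-plane $\operatorname{Re}\ge\vartheta>0$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly. Choose $\vartheta\in(0,\sigma/r)$ different from the real part of every eigenvalue. Then there are $\epsilon>0$ and a finite-rank projection $\Pi_u$ commuting with $\mathcal U$ such that, for $z\ge0$,
$$\|\mathcal U(z)(1-\Pi_u)\|\le C\exp((\vartheta-\epsilon)z),\qquad\|\mathcal U(-z)\Pi_u\|\le C\exp(-(\vartheta+\epsilon)z).$$

By density, there is a space $Y$ of equivariant $C_c^\infty$ functions that $\Pi_u$ maps isomorphically onto its range. The rescaled source $\tilde h$ satisfies $\|\tilde h\|_{L^2_zX}=\|h\|_{\rm src}$. Define $\mathsf p(h)\in Y$ by
$$\Pi_u\mathsf p(h)=-\int_0^\infty\mathcal U(-z)\Pi_u\tilde h(z)\,dz .$$
Then $\Pi_u\tilde a(z)=-\int_z^\infty\mathcal U(z-z')\Pi_u\tilde h(z')\,dz'$. Duhamel's formula for the other component and Young's inequality give
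$$\int_0^\infty\exp(-2\vartheta z)\|\tilde a\|_X^2\,dz\le C\|h\|^2_{\rm src}.$$
Finally, $\omega\le C\tau^{2\sigma/r-1}\ell^{-2\sigma}$ because $2\sigma<r$. So the integral in the proposition is at most $CT^{2\sigma/r}\int\exp(-2\sigma z/r)\|\tilde a\|_X^2dz$. ∎

## 6. The kinetic energy estimate

Let $F=\mathcal M+G$ be an equivariant solution from Lemma 5 with $\|F-\bar M\|\le2\delta$. Define
$$\mathcal D_j=\int\mathsf w\lambda|\ell^j\nabla^jG|^2_{W_j,\nu}\,dx,\qquad\mathcal A_j=\int\mathsf w\omega|\ell^j\nabla^ja|^2\,dx,$$
and let $\mathcal D,\mathcal A$ be their sums over $j\le s$. Put
$$\mathcal N(t)=\sup_{[0,t]}\|F-\bar M\|^2+\int_0^t(\mathcal D+\mathcal A)\,dt'.$$

**Proposition 8.** *For large $s$,*
$$\mathcal N(t)\le C\Big(\mathcal N(0)+T^{2\sigma/r}+\int_0^t\!\!\int_{|x|\le\varepsilon/4}\mathsf w\omega|a|^2_{s-1}\,dx\,dt'\Big).$$

*Proof.* In this proof we build $W_j$ and $\mathcal W_j$ with $\mathcal M$ in place of $\bar M$. By Lemma 4(i), this changes the norms only by bounded factors. Sums over tensor indices are understood.

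**Step 1: an equation without loss of derivatives.** Put
$$f_j=\mathcal M\psi\cdot\nabla^ja+\nabla^jG,\qquad\mathcal E_j=\iint f_j^2/\mathcal W_j\,dZ\,dx .\tag{6.1}$$
Derivatives of microscopic functions are microscopic, so $f_j-\mathbb Pf_j=\nabla^jG$. The projection $\mathbb P$ is bounded for $|\cdot|_{W_j}$. Hence $\mathcal E:=\sum_j\mathcal E_j\asymp\|F-\bar M\|^2$.

Let $\mathcal R=(1-\mathbb P)(v\cdot\nabla\mathcal M)$. By (3.5), equation (1.1) reads
$$\mathcal M\psi\cdot\mathsf E(a)+\mathcal R+\mathcal TG=L_{\mathcal M}G+Q(G,G).$$
Define
$$\begin{aligned}
\mathsf K_j&=[\nabla^j,A]\cdot\nabla a+\nabla^j\big(\mathsf b(t,x,a)\big),\\
\mathcal R_j&=\nabla^j\mathcal R-(1-\mathbb P)\big(\mathcal M\psi\cdot(v\cdot\nabla)\nabla^ja\big),\\
\Gamma_j&=[\nabla^j,L_{\mathcal M}]G+\nabla^jQ(G,G).
\end{aligned}$$
Apply $\nabla^j$ to the equation, and use (3.5) and $\mathsf E(a)=\mathsf g$. This gives
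$$\mathcal Tf_j=L_{\mathcal M}f_j+\Gamma_j+\mathcal T(\mathcal M\psi)\cdot\nabla^ja-\mathcal M\psi\cdot\mathsf K_j-\mathcal R_j-[\nabla^j,\mathcal M\psi]\cdot\mathsf g .\tag{6.2}$$
Both $\mathcal R_j$ and $\Gamma_j$ are microscopic. The chain rule and (3.6) give
$$|\ell^j\mathsf K_j|+|\ell^j\mathcal R_j|_{W_j}\le C\omega(|a|_j+\mathbf 1_{|x|\le1}),\qquad\big|\ell^j[\nabla^j,\mathcal M\psi]\cdot\mathsf g\big|_{W_j}\le C\omega([G]_j+\delta|a|_j).\tag{6.3}$$
For small $\delta$, (3.2) and (3.6) give $|\partial_ta|+c|\nabla a|\le C_0\omega$. Therefore
$$|\mathcal T\mathcal M|+|\mathcal T(\mathcal M\psi)|\le C_0\omega(1+\hat e)^3\mathcal M .\tag{6.4}$$

On compact time intervals $f_j\in L^2_tL^2(\nu/\mathcal W_j)$, and the right side of (6.2) lies in $L^2_tL^2(1/(\nu\mathcal W_j))$. We may thus integrate along straight lines. With $\phi=\ell^jf_j/W_j$, (3.3), (3.4) and (6.4) give
$$\frac d{dt}\mathcal E_j\le\int\mathsf w\Big\langle2\phi\,\ell^j\mathcal Tf_j+\phi^2\Big(2j\frac{\mathcal T\ell}\ell\mathcal M+C_0\omega(1+\hat e)^3\mathcal M+C\omega\eta P_{k_j}\Big)\Big\rangle dx .\tag{6.5}$$

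Put $b=\ell^j\nabla^ja$ and
$$\phi^\perp=\phi-\psi\cdot b=\frac{\ell^j\nabla^jG-\eta P_{k_j}\psi\cdot b}{W_j},\qquad\Delta^2=\langle\nu W_j(\phi^\perp)^2\rangle .$$
Then $\Delta^2\le2|\ell^j\nabla^jG|^2_{W_j,\nu}+C\eta|b|^2$. Since $\lambda\eta\le1$,
$$\int\mathsf w\lambda\Delta^2dx\le C(\mathcal D_j+\mathcal E).\tag{6.6}$$

**Step 2: collision terms.** By (2.5) and $\lambda\eta\le1$, the term $L_{\mathcal M}f_j$ contributes at most $-C^{-1}\mathcal D_j+C\mathcal E$ to (6.5).

Since $\Gamma_j$ is microscopic, we may pair it with $\phi^\perp$ instead of $\phi$. In the commutator write $\mathcal M=\bar M+(\mathcal M-\bar M)$. Then (2.3) and Lemma 4(iii), (iv) give
$$\int\mathsf w\,|\langle\phi^\perp\ell^j\Gamma_j\rangle|\,dx\le C(\mathcal D_j+\mathcal E)^{1/2}\Big(\sum_{m<j}\mathcal D_m+\delta^2\mathcal D\Big)^{1/2}.$$

**Step 3: the other terms.** Insert $\phi=\psi\cdot b+\phi^\perp$ in the rest of (6.5).

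- The term $\mathcal R_j$ pairs only with $\phi^\perp$. By (6.3) and (6.4), all terms linear in $\phi^\perp$ are at most $C\omega\Delta(|a|_j+[G]_j+\mathbf 1_{|x|\le1})$.
- By Lemma 4(i), the terms quadratic in $\phi^\perp$ are at most $C\omega\ell^{-\kappa/2}\Delta^2$.
- The commutator with $\mathsf g$, paired with $\psi\cdot b$, is at most $C\omega|b|([G]_j+\delta|a|_j)$.
- The tail term gives $C\omega\eta|b|^2\le C|b|^2$.
- The terms covered by (6.4) give $C_0\omega|b|^2$.

Use (3.5) for the term with $\mathcal T\ell$, and apply Young's inequality. The part of the integrand not treated in Step 2 is at most $\mathsf w$ times
$$2\mathcal Q_j+(C_0+C\delta)\omega|b|^2+C\omega|a|^2_{j-1}+C|b|^2+\omega\ell^{\kappa/2}\mathbf 1_{|x|\le1}+C\omega\ell^{-\kappa/2}\big(\Delta^2+[G]_j^2\big),\tag{6.7}$$
where
$$\mathcal Q_j=\frac j\ell\,b\cdot\mathsf H(\partial_t\ell+A\cdot\nabla\ell)b-b\cdot\mathsf H\ell^j\mathsf K_j .$$

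On $\Omega$ we have
$$\ell^j\mathsf K_j=\ell^j[\nabla^j,\bar A]\cdot\nabla a+\mathsf Cb+O\big(\omega(|a|_{j-1}+\delta|a|_j)\big),\qquad|\mathsf C|\le C_0\omega .$$
Replacing $\mathsf H$ and $A$ by their values at $a=0$ costs $C\delta\omega|a|_j^2$. Lemma 6 then gives
$$2\mathcal Q_j\le(-c_0j+C_0+C\delta)\omega|b|^2+C\omega|a|^2_{j-1}\quad\text{on }\Omega .$$
Outside $\Omega$ we have $\ell\asymp1$. There the same bound holds after adding $C(|a|_j^2+\mathbf 1_{|x|\le1})$.

For every $\epsilon>0$ we have $\omega\ell^{-\kappa/2}=\lambda\ell^{\kappa/2}\le\epsilon\lambda+C_\epsilon$. By (6.6), the last term of (6.7) therefore contributes $C\epsilon\mathcal D+C_\epsilon\mathcal E$. (Where $\ell\gtrsim1$, use the bounds of this step with $\nu$ omitted from $\Delta$; none of them needs that factor.) Since $\kappa/2\ge7\sigma$,
$$\int_{|x|\le1}\mathsf w\omega\ell^{\kappa/2}dx\le\int_{|x|\le1}\ell^{2\sigma-r-3}dx\le C\tau^{2\sigma/r-1}.$$

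**Step 4: summation.** We have shown that
$$\frac d{dt}\mathcal E_j+C^{-1}\mathcal D_j\le(C_0-c_0j+C\delta)\mathcal A_j+C\sum_{m<j}(\mathcal D_m+\mathcal A_m)+C(\epsilon+\delta^2)\mathcal D+C_\epsilon\mathcal E+C\tau^{2\sigma/r-1}.$$
Choose $s$ with $c_0s\ge C_0+2$. Sum with coefficients $1=\beta_s\ll\beta_{s-1}\ll\dots\ll\beta_0$, which absorbs the terms $\mathcal D_m$. Then take $\epsilon$ and $\delta$ small. The result is
$$\frac d{dt}\sum_j\beta_j\mathcal E_j+C^{-1}(\mathcal D+\mathcal A)\le C\sum_{j<s}\mathcal A_j+C\mathcal E+C\tau^{2\sigma/r-1}.$$
The part of $\sum_{j<s}\mathcal A_j$ coming from $|x|>\varepsilon/4$ is at most $C\mathcal E$. Gronwall's lemma finishes the proof. ∎

## 7. Proof of Theorem 2

**The data.** For $p$ in the closed unit ball of $Y$, define $a(0)$ by (5.2), and let $\mathcal M_p$ be the corresponding local Maxwellian. For small $T$, the function $a(0)$ is supported in $|x|\le\varepsilon/4$, and $\int\mathsf w|a(0)|_s^2\,dx\le CT^{2\sigma/r}$.

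Let $\varphi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$F_{0,p}=\varphi(e/R)\,\mathcal M_p+(1-\varphi(e/R))\,M_\infty+\varphi(e)\,\psi_{p,R}.$$
Here $\psi_{p,R}(x,\cdot)$ is the unique collision invariant for which $F_{0,p}$ and $\mathcal M_p$ have the same moments. It vanishes for $|x|\ge\varepsilon$. As $R\to\infty$, its coefficients tend to zero with all their derivatives, uniformly in $p$.

Choose $R$ large, depending on $T$. Then $F_{0,p}$ is positive and equivariant, it depends continuously on $p$, and
$$F_{0,p}-M_\infty\in C_c^\infty,\qquad\|F_{0,p}-\bar M(0)\|^2\le CT^{2\sigma/r}.$$
By Lemma 5, the solution $F_p$ continues in $[0,T)$ as long as the continuous nondecreasing function $\mathcal N_p$ stays below $4\delta^2$.

**The source.** Let $\chi_1(x)=\chi(2x)$, which is supported in $\Omega$. Since $\mathsf E(a)=\mathsf g$, the function $\chi_1a$ solves (5.1) with
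$$h_p=\chi_1\big[\mathsf g-(A-\bar A)\cdot\nabla a-(\mathsf b-\mathsf Ca)\big]+(\bar A\cdot\nabla\chi_1)a .$$
The second and third terms in the bracket are at least quadratic in $a$. On the support of $\nabla\chi_1$ we have $\ell\asymp1$. So Lemma 4(iv) and (3.6) give
$$|h_p|_{s-1}\le C\omega\big(\ell^\sigma|a|_s+[G]_s\big).$$
Since $\tau\omega\le C$ and $\omega\ell^{-2\sigma}\le\lambda$, it follows that
$$\tau\int\mathsf w\ell^{-2\sigma}|h_p|^2_{s-1}\,dx\le C(\mathcal A+\mathcal D).$$
Put $h_p^\sharp=\varphi(\mathcal N_p/\delta^2)h_p$, extended by zero once $\mathcal N_p$ reaches $2\delta^2$. Then $\|h_p^\sharp\|_{\rm src}\le C\delta$. For small $\delta$, the map $p\mapsto\mathsf p(h_p^\sharp)$ therefore sends the unit ball of $Y$ into itself.

**Continuity.** Let $p_m\to p$. Consider a compact interval $[0,t_1]\subset[0,T)$ on which $\mathcal N_p\le3\delta^2$. By Lemma 5, $\mathcal N_{p_m}\to\mathcal N_p$ uniformly on it, and $h_{p_m}\to h_p$ in $C_tH^{s-1}$.

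If $\mathcal N_p(t_1)=3\delta^2$, then $h_p^\sharp$ vanishes after $t_1$, and so does $h^\sharp_{p_m}$ for large $m$. In every case, then, $h^\sharp_{p_m}\to h_p^\sharp$ locally in time. The sequence is bounded for $\|\cdot\|_{\rm src}$, so it converges weakly. Since $\mathsf p$ is bounded and has finite rank, $\mathsf p(h^\sharp_{p_m})\to\mathsf p(h_p^\sharp)$.

**Closing the estimates.** By Brouwer's theorem there is $p$ with $p=\mathsf p(h_p^\sharp)$. As long as $\mathcal N_p\le\delta^2$, we have $h_p^\sharp=h_p$. By uniqueness for (5.1), $\chi_1a$ coincides on that time interval with the solution of Proposition 7 for the source $h_p^\sharp$. Propositions 7 and 8 then give
$$\mathcal N_p\le CT^{2\sigma/r}.$$
For small $T$ this is less than $\delta^2/2$. By continuity, $F=F_p$ exists on all of $[0,T)$ and satisfies $\|F-\bar M\|\le\delta$ there.

**Conclusion.** Since $k_s\ge k$, Lemma 5 gives assertion 1 of Theorem 1. Away from $x=0$ we have $\ell\asymp1$, which gives assertion 2. Lemma 4(iv) gives $|a|\le C\delta\ell^\sigma$, which is (1.4). At $x=0$ we have $\ell\to0$ and $S_\circ=r^{-1}\Sigma(0)\tau^{1/r-1}$, which gives assertion 3. ∎
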